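\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,esint}
\newtheorem{Th}{Theorem}
\newtheorem{Co}{Corollary}
\newtheorem{Lm}{Lemma}
\newtheorem{Lma}{Lemma}[section]
\newtheorem{Rm}{Remark}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\fin}{\hfill$\Box$}

\begin{document}
\title{Sub-criticality of Yang--Mills Systems with Square Integrable Potentials.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract :} Let $m\ge5$ and let $G$ be a compact Lie group. We study the
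Yang--Mills system
\[
d_A^*F_A=0
\]
and its heat flow in dimension $m$, assuming only that $A$ and its curvature $F_A$ are in
$L^2$. We prove that the gauge of least $L^2$ norm is controlled by the curvature without any
smallness assumption, and that it satisfies Uhlenbeck's estimates when the curvature is small
in the critical Morrey space. Three results follow in every dimension. Stationary solutions are
smooth outside a closed $\cH^{m-4}$-null set. The Yang--Mills Plateau problem has solutions,
and their interior singular set has codimension at least five. The Yang--Mills flow on $\R^m$
has a global, partially regular weak solution for every initial connection of finite energy.

\section{Introduction}

Rivi\`ere showed that the systems $-\Delta u=\Omega\cdot\nabla u$ (\cite{Ri1}) and
$-\Delta v=\Omega\,v$ (\cite{Ri2}), with $\Omega$ antisymmetric, become sub-critical after a
change of gauge. Both constructions are modelled on Uhlenbeck's Coulomb gauge \cite{Uh}. We
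first recall the form that her theorem takes in high dimension.

Let $G\subset SO(n)$ be a closed connected subgroup with Lie algebra $\g\subset so(n)$, and give
matrices the Hilbert--Schmidt scalar product. For a $\g$-valued 1-form $A$ on an open set
$U\subset\R^m$ and a map $g:U\to G$, put
\[
F_A=dA+A\wedge A,\qquad A^g=g^{-1}dg+g^{-1}Ag .
\]
With $|F|^2=\sum_{i<j}|F_{ij}|^2$, the scale invariant norm of the curvature is
\[
\|F\|_{M(U)}^2=\sup_{B_r(x)\subset U}\ r^{4-m}\int_{B_r(x)}|F|^2 .
\]
Balls written without a centre are centred at the origin.

\begin{Th}\label{th-1} \cite{MR}, \cite{TT}
Let $m\ge4$. There exist $\ep,C>0$ such that every smooth $A$ on $\overline{B_1}$ with
$\|F_A\|_{M(B_1)}\le\ep$ has a gauge $a=A^g$ in which $d^*a=0$ and
\be\label{I.1}
\sup_{x\in B_{1/2},\ r\le1/8}\ r^{4-m}\int_{B_r(x)}\big(|\nabla a|^2+|a|^4\big)
\le C\,\|F_A\|^2_{M(B_1)} .
\ee
\fin
\end{Th}
In such a gauge the Yang--Mills system is sub-critical. However, theorem~\ref{th-1} is proved by
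a continuity argument which needs $A$ to be smooth, and above dimension four the connections
produced by the calculus of variations are not smooth. The regularity theorem of \cite{MR}
therefore assumes that $A$ can be approximated by smooth connections with small Morrey norm, and
that of \cite{TT} assumes that $A$ is already smooth outside a small set. Removing such
assumptions is a central problem of the programme described in \cite{Ri3}. In dimension five
this was done by Caniato and Rivi\`ere \cite{CR}, for the weak connections of Petrache and
Rivi\`ere \cite{PR1}.

The remarks in the introduction of \cite{Ri2} suggest two directions for gauge constructions:
to replace the continuity argument by a minimization, and to work in Morrey spaces in higher
dimension. We follow both of them for the Yang--Mills system, in the class
\[
\cA(U)=\{A\in L^2(U,\R^m\otimes\g)\ :\ F_A\in L^2(U)\},
\]
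where $F_A$ is taken in the sense of distributions. A \emph{gauge change} is a map
$g\in W^{1,2}(U,G)$. It preserves $\cA(U)$, and $F_{A^g}=g^{-1}F_Ag$. We call $A$
\emph{weakly Yang--Mills} if
\be\label{I.2}
\int\la F_A,d_A\phi\ra=0
\ee
for all smooth compactly supported $\g$-valued 1-forms $\phi$.\footnote{By mollification,
identities of this type extend to compactly supported $\phi\in W^{1,2}\cap L^\infty$. This class
is stable under conjugation by gauge changes, so the identities are gauge invariant. We use
this freely.} We call $A$ \emph{stationary} if moreover, for all $X\in C_c^\infty(U,\R^m)$,
\be\label{I.3}
\int T_{ij}\,\p_iX_j=0,\qquad T_{ij}=|F|^2\delta_{ij}-2S_{ij},\qquad
S_{ij}=\sum_l\la F_{il},F_{jl}\ra .
\ee
This says that the energy $\int|F_A|^2$ is critical under diffeomorphisms. A point is
\emph{regular} if $A$ is smooth near it in some local gauge. The other points form the closed
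set $\mathrm{Sing}\,A$. Two smooth gauges differ by a smooth map, so $A$ defines a smooth
connection on a smooth bundle over $U\setminus\mathrm{Sing}\,A$.

For $A\in\cA(U)$ the nonlinear terms $A\wedge A$ and $[A,F_A]$ are merely in $L^1$, and linear
elliptic theory does not even give back $A\in L^2$. The following theorem overcomes this.

\begin{Th}\label{th-2}
Let $m\ge4$. There exist $p>2$ and $\ep_0,C>0$, depending only on $m$ and $G$, with the
following properties. Every $A\in\cA(B_1)$ has a gauge $a=A^g$ of least $L^2(B_1)$ norm. Any
such gauge satisfies $d^*a=0$ and
\be\label{I.4}
\|a\|_{L^2(B_1)}+\|a\|_{L^p(B_{1/2})}\le C\,\|F_A\|_{L^2(B_1)} .
\ee
If $\|F_A\|_{M(B_1)}\le\ep_0$, it also satisfies (\ref{I.1}).\fin
\end{Th}
Estimate (\ref{I.4}) requires no smallness, and it yields compactness.

\begin{Co}\label{co-1}
Let $m\ge4$ and let $A_k\in\cA(U)$ have curvatures bounded in $L^2(U)$.

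(i) On every ball $B\subset U$ there are gauge changes $g_k$ and $a\in\cA(B)$ such that, along a
subsequence, $A_k^{g_k}\to a$ strongly in $L^2_{loc}(B)$ and the curvatures converge weakly to
$F_a$.

(ii) If $A_k\rightharpoonup A$ weakly in $L^2(U)$, then $A\in\cA(U)$ and
$F_{A_k}\rightharpoonup F_A$. In (i) one may then assume that $g_k\to g$ a.e., with $a=A^g$. If
the $A_k$ are weakly Yang--Mills, so is $A$.\fin
\end{Co}
We give three applications. The first is the partial regularity of stationary connections.

\begin{Th}\label{th-3}
Let $m\ge4$ and let $A\in\cA(U)$ be stationary. There is $\ep_3=\ep_3(m,G)>0$ such that $x$ is
regular as soon as $r^{4-m}\int_{B_r(x)}|F_A|^2<\ep_3$ for one ball $B_r(x)\subset U$. In
particular $\cH^{m-4}(\mathrm{Sing}\,A)=0$.\fin
\end{Th}
The second is the Plateau problem. We call $A\in\cA(U)$ \emph{minimizing in $U$} if its energy
does not exceed that of any $A'\in\cA(U)$ equal to $A$ outside a compact subset of $U$.

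\begin{Th}\label{th-4}
Let $m\ge5$ and $A^0\in\cA(B_2)$. The energy attains its minimum on
$\{A\in\cA(B_2):A=A^0\mbox{ in }B_2\setminus B_1\}$. Every connection $A$ that is minimizing in
an open set $U$ is stationary and satisfies
\[
\dim_{\cH}\mathrm{Sing}\,A\le m-5 .
\]
If $m=5$, then $\mathrm{Sing}\,A$ is discrete in $U$.\fin
\end{Th}
A boundary connection on $S^{m-1}$ is prescribed by taking for $A^0$ its pull-back by $x/|x|$.
Singular minimizers do exist in dimension five, see \cite{Pe}.

The third application concerns the flow $\p_tA=-d_A^*F_A$. Write $E=\p_tA$ and $F=F_{A(t)}$. We
call $A$ a \emph{weak solution} if $A$, $E$ and $F$ are locally square integrable in space-time
and
\be\label{I.5}
\iint\la E,\phi\ra+\la F,d_A\phi\ra=0
\ee
for all smooth compactly supported $\phi$. Such an $A$ is a connection $\bA\in\cA_{loc}$ on
space-time, with curvature $\bF=F+dt\wedge E$. Its regular points are those of $\bA$.

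\begin{Th}\label{th-5}
Let $m\ge5$ and let $A^0\in\cA_{loc}(\R^m)$ have energy $Y_0<\infty$. There is a weak solution
$A$ of the Yang--Mills flow on $\R^m\times(0,\infty)$ with $A-A^0\in C([0,\infty),L^2)$,
$A(0)=A^0$ and
\be\label{I.6}
\int|F_{A(t)}|^2+2\int_0^t\!\!\int|\p_tA|^2\le Y_0\qquad\mbox{for a.e. }t .
\ee
Its singular set has finite $(m-2)$-dimensional parabolic Hausdorff measure in
$\R^m\times[t_1,t_2]$, for all $0<t_1<t_2<\infty$.\fin
\end{Th}

Theorem~\ref{th-2} rests on two observations. First, mollifying $A\in\cA$ destroys the $L^2$
bound on the curvature but preserves its convergence in $L^1$, and this is enough to construct
radial gauges. Second, when the gauge of least norm is compared with a radial gauge on an
arbitrary ball, it turns out to be an almost minimizing harmonic map into $G$. The method of
Hardt, Kinderlehrer and Lin \cite{HKL} then applies. Radial gauges with an averaged centre
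appear in \cite{TT}. Minimizing gauges were used by H\'elein \cite{He} and Schikorra \cite{Sc},
and by Y.~Wang \cite{Wg} for Sobolev connections in dimension four. The comparison in section 4
follows an idea of Lin \cite{Li} for harmonic maps. Section 5 uses elliptic regularization as in
\cite{Il} and \cite{ST}.

\begin{Rm}
The weak connections of \cite{PR1}, \cite{PR2} and \cite{CR} are elements of $\cA$ satisfying an
additional condition on their four-dimensional slices. For them, weak closure is proved in
\cite{PR1} for $m=5$ and in \cite{PR2} for all $m$. The five-dimensional cases of
theorem~\ref{th-4} and of (\ref{I.1}) and theorem~\ref{th-3} go back to \cite{PR1} and
\cite{CR}. To our knowledge the regularity statements are new for $m\ge6$, also in that class.
We use no slicing condition. In fact theorem~\ref{th-2} with $m=4$ shows that an $L^2$
connection with $L^2$ curvature on a four-dimensional slice is always locally gauge equivalent
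to a $W^{1,2}$ connection.
\end{Rm}
\begin{Rm}
In dimension four the flow is well understood (\cite{St}, \cite{Wa}). For $m\ge5$ smooth
solutions can blow up in finite time (\cite{Na}), and we know of no earlier construction of
global weak solutions for general data. Theorem~\ref{th-5} is the counterpart of the theorem of
Chen and Struwe \cite{CS} for harmonic maps.
\end{Rm}
\begin{Rm}
We treat only the Euclidean metric, and we claim neither boundary regularity nor uniqueness. We
do not decide whether the bound $m-5$ holds for all stationary connections, as conjectured by
Tian \cite{Ti}. The analogous conjecture for harmonic maps has recently been disproved
\cite{JLY}.
\end{Rm}

Section 2 contains the proofs of theorem~\ref{th-2} and corollary~\ref{co-1}. It relies on the
radial gauge, whose construction is deferred to the appendix. In section 3 we prove a regularity
lemma for the flow and deduce theorem~\ref{th-3}. Sections 4 and 5 prove theorems~\ref{th-4}
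and~\ref{th-5}. Throughout, $\alpha*\beta$ stands for a bilinear expression with constant
coefficients, and $I_1f(x)=\int|x-y|^{1-m}f(y)\,dy$.

\section{Proof of theorem~\ref{th-2} and corollary~\ref{co-1}.}

We shall use the following known results.
\begin{itemize}
\item[(a)] Every $W^{1,2}$ map from a ball to a closed manifold has a $W^{1,2}$ lift to the
universal cover (\cite{BC}).
\item[(b)] Let $K\subset\R^N$ be a closed simply connected manifold and $B$ a ball. If
$v\in W^{1,2}(B,\R^N)$ has its trace in $K$, there is $w\in W^{1,2}(B,K)$ with the same trace and
$\|dw\|_{L^2}\le C_K\|dv\|_{L^2}$ (\cite[section 6]{HL}, \cite{HKL}).
\item[(c)] (Fefferman--Phong inequality, \cite{CF}.) Put
$[V]_p=\sup_{x,r}r\,(\fint_{B_r(x)}|V|^p)^{1/p}$. For $1<s<p\le m$ and compactly supported $w$
and $f$,
\be\label{II.1}
\|Vw\|_{L^s}\le C[V]_p\|\nabla w\|_{L^s},\qquad \|V\,I_1f\|_{L^s}\le C[V]_p\|f\|_{L^s} .
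\ee
The second form follows from the first, since $\|\nabla I_1f\|_{L^s}\le C\|f\|_{L^s}$.
\end{itemize}
We call $a\in\cA(B_1)$ \emph{reduced} if $\|a\|_{L^2}\le\|a^g\|_{L^2}$ for every gauge change $g$
equal to $Id$ outside a compact set. This property passes to smaller balls and is invariant
under the scaling $a\mapsto r\,a(x+r\,\cdot)$. Taking $g=e^{t\xi}$ and using
$\la a_i,[a_i,\xi]\ra=0$, we see that a reduced form satisfies $d^*a=0$. Hence, with $F=F_a$,
\be\label{II.2}
da=F-a\wedge a,\qquad d^*a=0,\qquad-\Delta a=d^*(F-a\wedge a).
\ee

\begin{Lm}\label{lm-1}
There is $p\in(2,5/2)$ such that every reduced $a\in\cA(B_1)$ satisfies
\[
\|a\|_{L^p(B_{1/2})}\le C\big(\|a\|_{L^2(B_1)}+\|F\|_{L^2(B_1)}\big).
\]
\end{Lm}
{\bf Proof of lemma~\ref{lm-1}.}
Fix a ball $B_R(x)\subset B_1$. We omit the centre from the notation. By lemma~\ref{lm-A1} we can
write $a=b^h$ in $B_R$, with $h\in W^{1,2}(B_R,G)$ and
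\[
\|b\|_{L^2(B_R)}\le\beta:=CR\,\|F\|_{L^2(B_R)} .
\]
Since $|b^h|=|dh+bh|$, we have $\big||a|-|dh|\big|\le|b|$. Let $\rho<R$, and let
$h'\in W^{1,2}(B_\rho,G)$ have the same trace as $h$. Comparing $a$ with its transform by
$h^{-1}h'$, extended by $Id$, gives
\be\label{II.3}
\|dh\|_{L^2(B_\rho)}\le\|dh'\|_{L^2(B_\rho)}+2\beta .
\ee
The universal cover of $G$ is $K\times\R^l$, with $K$ compact and simply connected. Embed $K$ in
some $\R^N$. Let $\tilde h$ be a lift of $h$ given by (a), and let $c$ be its mean over $B_R$.
For $R/2\le\rho'<\rho<R$, take a cut-off $\eta\in C_c^\infty(B_\rho)$ equal to 1 on $B_{\rho'}$,
and put $v=\tilde h-\eta(\tilde h-c)$. Apply (b) to the $\R^N$ component of $v$, keep its $\R^l$
component, and project the result to $G$. This gives an admissible $h'$ with
$\|dh'\|_{L^2(B_\rho)}\le C\|dv\|_{L^2(B_\rho)}$. So (\ref{II.3}) implies
\[
\int_{B_{\rho'}}|dh|^2\le C\int_{B_\rho\setminus B_{\rho'}}|dh|^2
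+\frac C{(\rho-\rho')^2}\int_{B_R}|\tilde h-c|^2+C\beta^2 .
\]
Filling the hole and applying the usual iteration lemma (\cite[chapter V]{Gi}), we obtain
\[
\int_{B_{R/2}}|dh|^2\le CR^{-2}\int_{B_R}|\tilde h-c|^2+C\beta^2 .
\]
We now use the Sobolev--Poincar\'e inequality with $q=2m/(m+2)$, and return from $dh$ to $a$:
\be\label{II.4}
\fint_{B_{R/2}}|a|^2\le C\Big(\fint_{B_R}|a|^q\Big)^{2/q}+CR^2\fint_{B_R}|F|^2 .
\ee
Put $\Phi^2=I_1(|F|^2{\bf 1}_{B_1})$. As $R\le1$, we have $R^2\fint_{B_R}|F|^2\le C\Phi^2$ at
every point of $B_R$. The last term of (\ref{II.4}) is thus at most $C\fint_{B_R}\Phi^2$.
Moreover $\|\Phi\|_{L^s(B_1)}\le C_s\|F\|_{L^2(B_1)}$ for $s<2m/(m-1)$. Gehring's lemma, in the
form \cite[chapter V, proposition 1.1]{Gi}, says that such a reverse H\"older inequality implies
$\|a\|_{L^p(B_{1/2})}\le C(\|a\|_{L^2(B_1)}+\|\Phi\|_{L^p(B_1)})$ for all $p>2$ close enough
to 2. The lemma follows.\fin

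\medskip
From now on $p$ is this exponent. The next lemma is linear.

\begin{Lm}\label{lm-2}
There is $\ep_1>0$ with the following property. Let $[V]_p\le\ep_1$. Let $\alpha$ be an
integrable compactly supported form such that $\omega=(d+d^*)\alpha$ lies in $L^{p/2}$ and
$|\omega|\le|V||\alpha|+f$, where $f\in L^2$ has compact support. Then
$\|\nabla\alpha\|_{L^2}\le C\|f\|_{L^2}$.
\end{Lm}
{\bf Proof of lemma~\ref{lm-2}.}
Since $-\Delta\alpha=(d+d^*)\omega$, we have $|\alpha|\le CI_1|\omega|$. Hence
$|\omega|\le L|\omega|+f$, where $Lu=C|V|I_1u$. The operator $L$ is positive. By (\ref{II.1}) it
has norm at most $1/2$ on both $L^{p/2}$ and $L^2$ when $\ep_1$ is small. Iterating gives
$|\omega|\le\sum_{j<k}L^jf+L^k|\omega|$, and the last term tends to 0 in $L^{p/2}$. Therefore
$\|\nabla\alpha\|_{L^2}=\|\omega\|_{L^2}\le2\|f\|_{L^2}$.\fin

\medskip
We introduce the scale invariant quantities
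\[
\delta(x,r)^2=r^{2-m}\int_{B_r(x)}|a|^2,\qquad \gamma(x,r)^2=r^{4-m}\int_{B_r(x)}|F|^2 .
\]

\begin{Lm}\label{lm-3}
There is $\vartheta\in(0,1/4)$ such that the following holds. Let $a\in\cA(B_1)$ be reduced, and
let $\ep:=\|a\|_{L^2(B_1)}+\|F\|_{M(B_1)}$ be small enough. Then for $x\in B_{3/4}$ and
$r\le1/4$,
\be\label{II.5}
\delta(x,\vartheta r)\le\tfrac12\vartheta^{1/2}\delta(x,r)+C\gamma(x,r).
\ee
Moreover $[a{\bf 1}_{B_{3/4}}]_p\le C\ep$, and the left-hand side of (\ref{I.1}) is at most
$C\ep^2$.
\end{Lm}
{\bf Proof of lemma~\ref{lm-3}.}
Rescale $B_r(x)$ to $B_1$, write $\delta,\gamma$ for the two quantities on this ball, and assume
$\delta\le1$. Let $a'$ be the Newtonian potential of $d^*({\bf 1}_{B_{1/2}}(F-a\wedge a))$. Then
$\|a'\|_{L^1(B_{1/2})}\le C(\gamma+\delta^2)$. By (\ref{II.2}), $a-a'$ is harmonic in $B_{1/2}$,
so $|a-a'|\le C(\delta+\gamma)$ in $B_{1/4}$. Lemma~\ref{lm-1} now gives
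$\|a'\|_{L^p(B_{1/4})}\le C(\delta+\gamma)$. Interpolating between $L^1$ and $L^p$, we find for
every $\lambda>0$
\[
\|a'\|_{L^2(B_{1/4})}\le\lambda(\delta+\gamma)+C_\lambda(\gamma+\delta^2).
\]
With $\lambda=\vartheta^{m/2}$ this yields
\[
\delta(x,\vartheta r)\le C\vartheta(\delta+\gamma)+C_\vartheta(\gamma+\delta^2).
\]
Fix $\vartheta$ with $C\vartheta\le\vartheta^{1/2}/4$. Then (\ref{II.5}) holds whenever
$\delta(x,r)$ is below a fixed threshold. We have $\delta(x,1/4)\le C\ep$ and $\gamma\le\ep$ on
all balls. For small $\ep$, induction therefore gives $\delta(x,r)\le C\ep$ and (\ref{II.5}) for
all $r\le1/4$. Lemma~\ref{lm-1}, applied on each ball, then gives
$[a{\bf 1}_{B_{3/4}}]_p\le C\ep$.

Let $x\in B_{1/2}$ and $r\le1/8$. Let $\eta$ be a cut-off between $B_r(x)$ and $B_{2r}(x)$, and
put $\alpha=\eta a$. By (\ref{II.2}), $(d+d^*)\alpha\in L^{p/2}$ and
\[
|(d+d^*)\alpha|\le C|a||\alpha|+\eta|F|+C|\nabla\eta||a| .
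\]
Lemma~\ref{lm-2} gives $\|\nabla\alpha\|^2_{L^2}\le C\ep^2r^{m-4}$. By (\ref{II.1}), the same
bound holds for $\int|a|^2|\alpha|^2$.\fin

\medskip
\noindent{\bf End of the proof of theorem~\ref{th-2}.}
A minimizing sequence for $g\mapsto\|dg+Ag\|_{L^2}$ is bounded in $W^{1,2}$, so a minimizer
exists. The corresponding form $a$ is reduced, and $\|a\|_{L^2(B_1)}\le C\|F_A\|_{L^2(B_1)}$ by
lemma~\ref{lm-A1}. Lemmas~\ref{lm-1} and~\ref{lm-3} give the two estimates.\fin

\medskip
\noindent{\bf Proof of corollary~\ref{co-1}.}
Let $a_k=A_k^{g_k}$ be a gauge of least norm on $B$. It is bounded in $L^2(B)$, and in
$L^p_{loc}(B)$ by lemma~\ref{lm-1}. By (\ref{II.2}) it is then bounded in $W^{1,p/2}_{loc}(B)$.
So a subsequence converges in $L^1_{loc}$ to some $a$, and by interpolation it converges in
$L^2_{loc}$. Hence $a_k\wedge a_k\to a\wedge a$ in $L^1_{loc}$, which proves (i).

In case (ii), $dg_k=g_ka_k-A_kg_k$ is bounded in $L^2(B)$. Along a subsequence $g_k\to g$ a.e.\
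and weakly in $W^{1,2}$, and the same identity gives $a=A^g$. Thus
$F_{A_k}=g_kF_{a_k}g_k^{-1}\rightharpoonup gF_ag^{-1}=F_A$ in $B$. The limit does not depend on
the subsequence. Finally, (\ref{I.2}) passes to the limit for $a_k$, because
$d_{a_k}\phi\to d_a\phi$ strongly in $L^2$.\fin

\section{Proof of theorem~\ref{th-3}.}

A weakly Yang--Mills connection is a time independent weak solution of the flow. The following
lemma will therefore serve for both theorem~\ref{th-3} and theorem~\ref{th-5}.

\begin{Lm}\label{lm-4}
Let $m\ge4$. There is $\ep_2>0$ such that, if $A$ is a weak solution of the flow in a
neighborhood of $\overline{B_1}\times[-1,1]$ and $\|F(t)\|_{M(B_1)}\le\ep_2$ for a.e.\
$t\in(-1,1)$, then the origin of space-time is a regular point.
\end{Lm}
{\bf Proof of lemma~\ref{lm-4}.}

\noindent{\bf Step 1 :} {\it The covariant derivative of $F$ is in $L^2$.}
For a.e.\ $t$ we have $d_A^*F=-E\in L^2(B_1)$. Put $A(t)$ in the gauge $a$ of
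theorem~\ref{th-2}, and keep the names $F$ and $E$ for the conjugated forms. As
$a\in W^{1,2}\cap L^4(B_{1/2})$, the Bianchi identity $d_aF=0$ follows by mollifying $a$. Let
$\eta$ be a cut-off between $B_{1/3}$ and $B_{1/2}$, and put $\alpha=\eta F$. Then
$(d+d^*)\alpha\in L^{4/3}$ and
\[
|(d+d^*)\alpha|\le C|a||\alpha|+\eta|E|+C|\nabla\eta||F| .
\]
Lemmas~\ref{lm-3} and~\ref{lm-2}, together with (\ref{II.1}), bound $\nabla\alpha$ and
$|a||\alpha|$ in $L^2$. We obtain the gauge invariant estimate
\be\label{III.1}
\|\nabla_AF\|_{L^2(B_{1/3})}\le C\big(\|E\|_{L^2(B_1)}+\|F\|_{L^2(B_1)}\big).
\ee
We also obtain the Weitzenb\"ock formula: for 2-forms $\psi\in W^{1,2}\cap L^\infty$ with compact
support in $B_{1/3}$,
\be\label{III.2}
\int\la E,d_A^*\psi\ra=-\int\la\nabla_AF,\nabla_A\psi\ra+\int\la F*F,\psi\ra .
\ee
Indeed, for smooth $a$, $\omega$ and $\psi$,
\[
\int\la d_a^*\omega,d_a^*\psi\ra+\la d_a\omega,d_a\psi\ra
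=\int\la\nabla_a\omega,\nabla_a\psi\ra+\la F_a*\omega,\psi\ra .
\]
We first approximate $a$ in $W^{1,2}\cap L^4$. We then let $\omega\to F$ in $W^{1,2}_{loc}$,
using (\ref{II.1}). Finally we approximate $\psi$ boundedly and in $W^{1,2}$.

\medskip
\noindent{\bf Step 2 :} {\it A Bochner inequality.}
We return to the original gauge and work in $Q=B_{1/3}\times(-1,1)$. Let
$\Psi(F)=v=\sqrt{1+|F|^2}$, let $0\le\zeta\in C_c^\infty(Q)$, and put
$\psi=\zeta\Psi'(F)=\zeta F/v$. The form $\psi$ is bounded, and $\nabla_A\psi\in L^2(Q)$ by
(\ref{III.1}). Hence $\psi(t)\in W^{1,2}\cap L^\infty$ for a.e.\ $t$. The difference quotient
$E_h=(A(t)-A(t-h))/h$ converges to $E$ in $L^2$, and
\[
F(t)-F(t-h)=h\,d_{A(t)}E_h-h^2E_h\wedge E_h .
\]
The convexity of $\Psi$ gives, for $h>0$,
\[
\iint\zeta\,\frac{\Psi(F(t))-\Psi(F(t-h))}h
\le\iint\la E_h,d_A^*\psi\ra-h\iint\la E_h\wedge E_h,\psi\ra .
\]
Letting $h\to0$, we get
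\be\label{III.3}
-\iint\Psi(F)\,\p_t\zeta\le\iint\la E,d_A^*\psi\ra .
\ee
We have $|\nabla v|\le|\nabla_AF|$ and
\[
\la\nabla_AF,\nabla_A\psi\ra=\nabla\zeta\cdot\nabla v
+\frac\zeta v\big(|\nabla_AF|^2-|\nabla v|^2\big)\ge\nabla\zeta\cdot\nabla v .
\]
So $v$ lies in $L^\infty_tL^2_x\cap L^2_tW^{1,2}_x$, and (\ref{III.2}) and (\ref{III.3}) show that
\be\label{III.4}
\p_tv-\Delta v\le C|F|\,v\qquad\mbox{weakly in }Q .
\ee

\noindent{\bf Step 3 :} {\it $F$ is locally bounded.}
Applying (\ref{II.1}) to $V=|F(t)|^{1/2}{\bf 1}_{B_{1/2}}$ gives
\[
\int|F|\,w^2\le C\ep_2\int|\nabla w|^2\qquad\mbox{for }w\in W^{1,2}_0(B_{1/3}).
\]
This allows Moser's iteration. Suppose $v\in L^q_{loc}$ with $q\ge2$. After Steklov averaging,
test (\ref{III.4}) with $\eta^2v\min(v,k)^{q-2}$, where $\eta$ is a cut-off. The potential term
is $C\iint|F|w^2$ with $w=\eta v\min(v,k)^{q/2-1}$. It can be absorbed if $\ep_2$ is small in
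terms of $q$. Letting $k\to\infty$ and using the parabolic Sobolev inequality, we obtain
$v\in L^{q(m+2)/m}_{loc}$. We fix $\ep_2$ so that finitely many steps give $v\in L^{m+3}_{loc}$.
The right-hand side of (\ref{III.4}) is then in $L^s_{loc}$ for some $s>(m+2)/2$, and so $v$ is
locally bounded.

\medskip
\noindent{\bf Step 4 :} {\it A gauge in space-time.}
In this step and the next, constants may depend on the solution, and all statements hold near
the origin. Since $F$ is bounded, the proof of (\ref{III.3}) also applies to $\Psi(F)=|F|^2/2$
and $\psi=\zeta F$. With $\zeta=\eta^2$ it gives
\[
\iint\eta^2|E|^2\le C\iint|F|^2\big(|\eta\,\p_t\eta|+|\nabla\eta|^2\big).
\]
Hence $\int|\bF|^2\le Cr^{m-1}$ on \emph{Euclidean} balls of radius $r$ in $\R^{m+1}$. In
dimension $m+1$ this reads $\gamma(z,r)\le Cr$. Theorem~\ref{th-2} therefore applies to $\bA$ on
a small ball of $\R^{m+1}$. It gives a Coulomb gauge $\ba=a+a_0\,dt$ in $W^{1,2}\cap L^4$. We
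again keep the names $F$, $E$ and $\bF$ in this gauge.

By (\ref{II.5}), $\delta(z,r)\le Cr^{1/2}$. So $f=|\bF|+|\ba|^2$ has mean at most $C/r$ on balls
of radius $r$. Cut $f$ off outside a small ball. By (\ref{II.2}), $|\ba|\le C+CI_1f$ near the
origin. Let $f^*$ be the maximal function of $f$. Splitting the integral $I_1f$ at the radius
$(2+f^*)^{-1}$ gives $I_1f\le C\log(2+f^*)$. As $f^*$ is in weak $L^1$, we conclude that
$\ba\in L^q$ for all $q<\infty$.

\medskip
\noindent{\bf Step 5 :} {\it Smoothness.}
The space-time Bianchi identity $\p_tF+[a_0,F]=d_aE$ holds in this gauge. Combined with
(\ref{III.2}) it gives
\be\label{III.5}
\p_tF-\Delta F=\nabla(a*F)+a*\nabla F+(a*a+a_0+F)*F ,
\ee
where $\nabla$ and $\Delta$ are spatial. By (\ref{III.1}), $\nabla F\in L^2$. If
$\nabla F\in L^s$, parabolic $L^q$ estimates give $\nabla F\in L^{s'}$ for every finite $s'$ with
$1/s'>1/s-1/(m+2)$. Thus $\nabla F\in L^q$ for all $q<\infty$.

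Let $\mathcal W^j$ be the algebra of functions whose derivatives $\p_t^l\p_x^\beta$ with
$2l+|\beta|\le j$ lie in every $L^q_{loc}$, $q<\infty$. Suppose $\ba\in\mathcal W^j$ and
$F\in\mathcal W^{j+1}$, which we know for $j=0$. Then $E=-d_a^*F\in\mathcal W^j$. The space-time
system (\ref{II.2}) gives $\nabla_{x,t}\ba\in\mathcal W^j$, so $\ba\in\mathcal W^{j+1}$. The
right-hand side of (\ref{III.5}) is now in $\mathcal W^j$, so $F\in\mathcal W^{j+2}$. By
induction $\ba$ is smooth.\fin

\medskip
\noindent{\bf End of the proof of theorem~\ref{th-3}.}
Put $\mu=|F|^2dx=\frac12\mathrm{tr}\,S\,dx$. Radial vector fields in (\ref{I.3}) give Price's
monotonicity formula \cite{Pr}, which we write at the origin:
\be\label{III.6}
R^{4-m}\mu(B_R)-r^{4-m}\mu(B_r)=2\int_{B_R\setminus B_r}|x|^{2-m}S(x,x)\ge0 .
\ee
If $r^{4-m}\mu(B_r(x))<\ep_3$, it follows that $\|F\|^2_{M(B_{r/2}(x))}\le C\ep_3$. For small
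$\ep_3$, lemma~\ref{lm-4} applies to the time independent solution $A$, after rescaling. It
provides a gauge change $g$ on space-time in which $A$ is smooth. For a.e.\ $t$, the map
$g(\cdot,t)$ is in $W^{1,2}$ and $A^{g(\cdot,t)}$ is smooth near $x$. So $x$ is regular.
Therefore
\be\label{III.7}
\mathrm{Sing}\,A\subset\{x:\theta(x)\ge\ep_3\},\qquad
\theta(x)=\lim_{r\to0}r^{4-m}\mu(B_r(x)).
\ee
This set is $\cH^{m-4}$-null because $|F|^2\in L^1$.\fin

\section{Proof of theorem~\ref{th-4}.}

\noindent{\bf Existence.}
Let $A_k$ be a minimizing sequence. By lemma~\ref{lm-A1}, some gauges $a_k=A_k^{g_k}$ are bounded
in $L^2(B_2)$. In $B_2\setminus B_1$ we have $dg_k=g_ka_k-A^0g_k$, which is bounded in $L^2$.
Choose $\rho_k\in(1,3/2)$ such that $g_k$ is bounded in $W^{1,2}(\p B_{\rho_k})$. Put
$\tilde g_k=g_k$ outside $B_1$, and
\[
\tilde g_k(x)=g_k\big(\min(2-|x|,\rho_k)\,x/|x|\big)\qquad\mbox{in }B_1 .
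\]
The maps $\tilde g_k$ are bounded in $W^{1,2}(B_2,G)$. The transform of $a_k$ by
$\tilde g_k^{-1}$ is therefore bounded in $L^2$. It equals $A^0$ outside $B_1$ and has the same
energy as $A_k$. By corollary~\ref{co-1}, a weak limit of these transforms is a minimizer.

\medskip
The class $\cA$ is stable under adding smooth compactly supported forms and under pull-back by
diffeomorphisms. Minimizing connections are therefore stationary. Minimality is preserved by
restriction to a ball and by gauge changes on that ball. The main step towards the dimension
bound is to show that the energy of minimizers cannot concentrate on a plane.

\begin{Lm}\label{lm-5}
Let $m\ge5$ and let $P$ be an $(m-4)$-plane through the origin. Let $A_k$ be minimizing in $B_5$,
and suppose that $|F_{A_k}|^2dx$ converges weakly to $\theta\,\cH^{m-4}|_P$ in $B_5$, for a
constant $\theta\ge0$. Then $\theta=0$.
\end{Lm}
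{\bf Proof of lemma~\ref{lm-5}.}
Write $x=(y,z)\in P\times\R^4$. The curvatures tend to 0 in $L^2_{loc}$ away from $P$. By
corollary~\ref{co-1}, a subsequence of $A_k^{g_k}$ converges in $L^2(B_3)$ to a form $a$ with
$F_a=0$. By lemma~\ref{lm-A1}, $a^h=0$ in $B_3$ for some $h$, and then $A_k^{g_kh}\to0$ in
$L^2(B_3)$. Consequently a gauge $a_k$ of $A_k$ of least $L^2(B_3)$ norm also tends to 0. By
(\ref{III.6}), the Morrey norm of the curvature tends to 0 on small balls away from $P$.
Lemma~\ref{lm-3} then gives
\be\label{IV.1}
a_k\to0\qquad\mbox{in }L^4_{loc}(B_3\setminus P).
\ee

Let $\lambda>0$ be small. Put $\varrho=|(|y|-1,z)|$ and $D_\tau=\{\varrho<\tau\}$. Take
$\chi=1-\chi_1(|y|)\chi_2(|z|)$, where the smooth cut-off $\chi_1$ goes from 1 to 0 on
$[1-\lambda/2,1]$, and $\chi_2$ goes from 1 to 0 on $[\lambda/2,\lambda]$. The form
$b_k=\chi a_k$ has the integrable curvature
\[
F_{b_k}=\chi F_{a_k}+d\chi\wedge a_k+(\chi^2-\chi)\,a_k\wedge a_k .
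\]
Outside $D_\lambda$, the last two terms vanish where $|z|<\lambda/2$. By (\ref{IV.1}),
\be\label{IV.2}
\|F_{b_k}-\chi F_{a_k}\|_{L^2(B_2\setminus D_\lambda)}\to0 .
\ee

We now discard the values of $b_k$ in $D_\lambda$. For $\tau\in(\lambda,2\lambda)$, let
$\Phi_\tau$ be the identity outside $D_\tau$. Inside $D_\tau$, let it fix $y/|y|$ and project the
vector $(|y|-1,z)\in\R^5$ radially onto the sphere of radius $\tau$. There
$|\nabla\Phi_\tau|\le C\tau/\varrho$, and $\varrho^{-4}$ is integrable near the origin of $\R^5$.
Hence, for every $f\ge0$,
\be\label{IV.3}
\frac1\lambda\int_\lambda^{2\lambda}\!\int_{D_\tau}(f\circ\Phi_\tau)\,
(1+|\nabla\Phi_\tau|)^4\,dx\,d\tau\le C\int_{D_{2\lambda}\setminus D_\lambda}f ,
\ee
with $C$ independent of $\lambda$. For smooth $b$ we have $F_{\Phi_\tau^*b}=\Phi_\tau^*F_b$,
because $\Phi_\tau\in W^{1,2}\cap L^\infty$. The mollifications of $b_k$ converge in $L^2$, and
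their curvatures converge in $L^1$, as in (\ref{A.1}). By (\ref{IV.3}) the identity therefore
persists for $b=b_k$ and a.e.\ $\tau$. For these $\tau$, the form $\Phi_\tau^*b_k$ lies in
$\cA(B_2)$ and equals $a_k$ outside $B_{3/2}$. We use the minimality of $a_k$ and average in
$\tau$:
\[
\int_{B_2}|F_{a_k}|^2\le\int_{B_2\setminus D_\lambda}|F_{b_k}|^2
+C\int_{D_{2\lambda}\setminus D_\lambda}|F_{b_k}|^2 .
\]
The function $\chi$ vanishes on $P\cap B_{1-\lambda/2}$, and
$\cH^{m-4}(P\cap D_{2\lambda})\le C\lambda$. Letting $k\to\infty$ and using (\ref{IV.2}), we get
\[
\theta\,\cH^{m-4}(P\cap B_{1-\lambda/2})\le C\lambda\,\theta .
\]
For small $\lambda$ this forces $\theta=0$.\fin

\medskip
\noindent{\bf End of the proof of theorem~\ref{th-4}.}
We apply Federer's dimension reduction \cite{Fe} to the tensors $S$ of (\ref{I.3}). Let $A$ be
minimizing. By (\ref{III.6}), its ratios $r^{4-m}\mu(B_r(x))$ are bounded by some $\Lambda$ near
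any given point.

Let $\mathcal M$ be the set of measures $S$ on $\R^m$, with values in the non-negative symmetric
matrices, that have the following two properties. First, $S$ is a weak limit of the tensors of
connections minimizing in $B_k$, as $k\to\infty$. Second, $\mu=\frac12\mathrm{tr}\,S$ satisfies
$\mu(B_r(x))\le\Lambda r^{m-4}$ on all balls. By a diagonal argument $\mathcal M$ is compact. It
contains the blow-ups of $A$ and the blow-ups of its own elements. Every $S\in\mathcal M$
satisfies (\ref{I.3}), and hence (\ref{III.6}). Its density $\theta_S(x)$ is thus upper
semicontinuous in $(S,x)$. Put $\Sigma(S)=\{\theta_S\ge\ep_3\}$. We use three facts.
\begin{itemize}
\item[(i)] A blow-up has constant density ratios at the origin. By (\ref{III.6}) and the
positivity of $S$, it satisfies $Sx=0$. Taking $X=\varphi\,x$ in (\ref{I.3}) then shows that
$\mu$ is invariant under the scaling $\mu\mapsto r^{4-m}\mu(r\,\cdot)$.
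\item[(ii)] If $Sx=0$, every blow-up $S'$ of $S$ at a point $x_0$ satisfies $S'x_0=0$. If $Se=0$
for a constant vector $e$, the same holds for $S'$, and taking $X=\varphi\,e$ in (\ref{I.3})
gives $\p_e\mu=0$.
\item[(iii)] If $\cH^s(\Sigma(S))>0$, then at $\cH^s$-almost every point of $\Sigma(S)$ some
blow-up $S'$ has $\cH^s(\Sigma(S'))>0$. Indeed, at almost every point $\Sigma(S)$ has positive
upper density for the Hausdorff content $\cH^s_\infty$, and $\theta$ is upper semicontinuous.
By (\ref{III.7}) the same applies to $\mathrm{Sing}\,A$.
\end{itemize}
Suppose that $\cH^s(\mathrm{Sing}\,A)>0$ for some $s>m-5$. We construct successive blow-ups $S$
with $\cH^s(\Sigma(S))>0$ which annihilate a subspace $P$, starting from $P=\{0\}$. As long as
$\dim P\le m-5$, the point in (iii) can be chosen outside $P$, and by (ii) the next blow-up
annihilates a larger subspace. We reach $\dim P=m-4$ with $\mu\ne0$. By (i) and (ii), $\mu$ is
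the product of $\cH^{m-4}|_P$ with a locally finite measure on $\R^4$ that is invariant under
dilations. Such a measure is a Dirac mass at the origin. This contradicts lemma~\ref{lm-5}.

If $m=5$ and singular points accumulate in $U$, some blow-up has a point $x_0\ne0$ in
$\Sigma(S)$. One more blow-up, at $x_0$, gives the same contradiction.\fin

\section{Proof of theorem~\ref{th-5}.}

\noindent{\bf Step 1 :} {\it An elliptic approximation.}
For $\ep>0$ we minimize
\[
\mathcal F_\ep(A)=\int_0^\infty e^{-t/\ep}\big(\ep K(t)+Y(t)\big)\,dt,\qquad
K=\int|\p_tA|^2,\quad Y=\int|F_{A(t)}|^2 ,
\]
among all $A$ with $A-A^0\in W^{1,2}_{loc}([0,\infty),L^2(\R^m))$ and $A(0)=A^0$. The constant
path gives $\inf\mathcal F_\ep\le\ep Y_0$. A minimizing sequence and its curvatures are bounded
in $L^2_{loc}$ of space-time. By corollary~\ref{co-1}, used in dimension $m+1$, a minimizer
$A^\ep$ exists. We drop the index $\ep$ in steps 1 and 2. The variation $A+s\,e^{t/\ep}\phi$
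gives
\be\label{V.1}
\iint\la E,\phi\ra+\la F,d_A\phi\ra+\ep\la E,\p_t\phi\ra=0 .
\ee
Next let $\zeta$ be smooth, with $\zeta(0)=0$ and $\zeta'\in C_c^\infty(0,\infty)$. The variation
$A(t+s\zeta(t))$ gives
\[
\int_0^\infty e^{-t/\ep}\Big[(\ep K-Y)\,\zeta'+\frac1\ep(\ep K+Y)\,\zeta\Big]dt=0 .
\]
By Fubini's theorem this means that $Y-\ep K=H$ a.e., where
\[
H(t)=\frac1\ep\int_t^\infty e^{-(s-t)/\ep}\,(\ep K+Y)(s)\,ds .
\]
Now $H\ge0$, $H(0)\le Y_0$ and $H'=(H-\ep K-Y)/\ep=-2K$. Therefore
\be\label{V.2}
2\int_0^\infty K\le Y_0,\qquad Y(t)+2\int_0^tK\le Y_0+\ep K(t)\quad\mbox{for a.e. }t .
\ee

\noindent{\bf Step 2 :} {\it Inner variations.}
Pull $\bA$ back by a diffeomorphism with compact support in $\R^m\times(0,\infty)$. The result
may have a $dt$ component. By lemma~\ref{lm-A2} it is gauge equivalent to an admissible path,
and the integrand of $\mathcal F_\ep$ is gauge invariant. So $\mathcal F_\ep$ is critical under
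these pull-backs. Put $J_j=\sum_i\la F_{ji},E_i\ra$. The spatial vector field $e^{t/\ep}Z$ and
the vector field $e^{t/\ep}\psi\,\p_t$ give, respectively,
\begin{align}
\iint T_{ij}\p_iZ_j&=2\iint J\cdot Z
+\ep\iint\big(2J\cdot\p_tZ+2\la E_i,E_j\ra\p_iZ_j-|E|^2\,\mathrm{div}Z\big),\label{V.3}\\
\iint|F|^2\p_t\psi&=2\iint\big(|E|^2\psi+J\cdot\nabla\psi\big)
+\ep\iint|E|^2\p_t\psi .\label{V.4}
\end{align}
By (\ref{V.2}), these identities extend to test functions with Gaussian decay in $x$, and the
terms carrying a factor $\ep$ are $O(\ep)$.

Let $\Gamma$ be the backward heat kernel with pole $(x_0,t_0)$, and let
$0\le\zeta\in C_c^\infty(0,t_0)$. Take $\psi=\zeta(t)(t_0-t)^2\Gamma$ and $Z=\nabla\psi$. With
$\xi=\nabla\log\Gamma$ we have
\[
\nabla^2\psi=\psi\Big(\xi\otimes\xi-\frac{Id}{2(t_0-t)}\Big),\qquad
\p_t\psi+\Delta\psi=\zeta'(t_0-t)^2\Gamma-\frac{2\psi}{t_0-t} .
\]
Add (\ref{V.3}) and (\ref{V.4}), and use $\mathrm{tr}\,S=2|F|^2$. This gives the monotonicity
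formula of \cite{Ha} and \cite{ChS}, up to an error:
\be\label{V.5}
\iint\zeta'\,(t_0-t)^2\,\Gamma\,|F|^2=2\iint\psi\,|E+\iota_\xi F|^2+O(\ep).
\ee

\noindent{\bf Step 3 :} {\it Passage to the limit.}
By (\ref{V.2}), along a sequence $\ep\to0$, the forms $A^\ep-A^0$ converge weakly in
$W^{1,2}_{loc}([0,\infty),L^2)$ to a limit $A-A^0$, and $A(0)=A^0$. By corollary~\ref{co-1} the
curvatures converge weakly to that of $A$. Inequality (\ref{I.6}) follows from (\ref{V.2}) by
lower semicontinuity.

On any ball of space-time, corollary~\ref{co-1} provides gauges $\ba^\ep$ that converge strongly
in $L^2_{loc}$ to a gauge of $\bA$. In these gauges (\ref{V.1}) holds with $\p_t\phi$ replaced by
$\p_t\phi+[a^\ep_0,\phi]$. Its last term tends to 0, and the other two converge. Returning to the
gauge $\bA$, we obtain (\ref{I.5}).

We may also assume that $|F_{A^\ep}|^2dx\,dt$ converges weakly to a measure $\mu$. By
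(\ref{V.2}), $\mu=\mu_t\,dt$ with $\mu_t(\R^m)\le Y_0$. By lower semicontinuity,
$|F_{A(t)}|^2dx\le\mu_t$ for a.e.\ $t$. From now on we consider only times that are Lebesgue
points of $t\mapsto\mu_t$ for the weak topology. On these times, (\ref{V.5}) shows that
\[
\Theta_{x_0,t_0}(t)=(t_0-t)^2\int\Gamma\,d\mu_t
\]
is non-increasing, for every pole $(x_0,t_0)$. Hence, for $s<t$ and $\rho>0$,
\be\label{V.6}
\rho^{4-m}\mu_t(B_\rho(x))\le C\,\Theta_{x,t+\rho^2}(t)\le C\,\Theta_{x,t+\rho^2}(s).
\ee

\noindent{\bf Step 4 :} {\it The singular set.}
Fix $t_1>0$. Taking $s<t_1/4$ in (\ref{V.6}), we find
\[
\rho^{4-m}\mu_t(B_\rho(x))\le\Lambda:=C\,t_1^{2-m/2}\,Y_0\qquad\mbox{for all }t\ge t_1/2
\mbox{ and all }x,\rho .
\]
Let $\bar t\ge t_1$ and $r^2<t_1/2$, and put
$Q_r=B_r(\bar x)\times(\bar t-r^2,\bar t+r^2)$. Let $\lambda\in(0,1/2)$. We apply (\ref{V.6})
with $(x,t)\in Q_{\lambda r}$ and $\rho\le\lambda r$, and we average over
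$s\in(\bar t-3\lambda^2r^2,\bar t-2\lambda^2r^2)$. Outside $B_r(\bar x)$ we estimate the Gaussian
integral on dyadic annuli, using $\Lambda$. The result is
\[
\rho^{4-m}\mu_t(B_\rho(x))\le C\lambda^{2-m}\,r^{2-m}\mu(Q_r)
+C\Lambda\,\lambda^{4-m}e^{-c/\lambda^2} .
\]
Choose $\lambda$ so that the last term is less than $\ep_2^2/2$. There is then $\ep_4>0$,
depending only on $m$, $G$ and $\Lambda$, such that $\mu(Q_r)\le\ep_4r^{m-2}$ implies
\[
\|F(t)\|_{M(B_{\lambda r}(\bar x))}\le\ep_2\qquad
\mbox{for a.e. $t$ with }|t-\bar t|<\lambda^2r^2 .
\]
In that case $(\bar x,\bar t)$ is regular, by lemma~\ref{lm-4} and parabolic scaling. So every
singular point with $\bar t\ge t_1$ satisfies $\mu(Q_r)>\ep_4r^{m-2}$ for all small $r$. The
measure $\mu$ is finite on $\R^m\times(0,t_2+1)$. Vitali's covering lemma in the parabolic metric
completes the proof of theorem~\ref{th-5}.\fin

\appendix
\section{Appendix}

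We construct here the two elementary gauges used above. Both come from the following
observations. Let $A\in L^2$ with $F_A\in L^1$. Then $dA=F_A-A\wedge A$ is in $L^1$, so the
mollifications $A_j$ of $A$ satisfy, locally,
\be\label{A.1}
A_j\to A\ \mbox{ in }L^2,\qquad F_{A_j}\to F_A\ \mbox{ in }L^1 .
\ee
On a ball, a preliminary dilation makes the $A_j$ smooth up to the boundary and the convergence
global.

Suppose now that smooth gauge changes $g_j$ satisfy
\be\label{A.2}
|A_j^{g_j}|\le f_j,\qquad f_j\to f\ \mbox{ in }L^1,\qquad f\in L^2 .
\ee
Then the functions $|dg_j|\le f_j+|A_j|$ are equi-integrable. Along a subsequence, $g_j\to g$
a.e.\ and $dg_j\rightharpoonup dg$ weakly in $L^1$. It follows that
$A_j^{g_j}\rightharpoonup A^g$ weakly in $L^1$, and so $|A^g|\le f$. In particular
$|dg|\le f+|A|$ is in $L^2$, and $g$ is a gauge change.

\begin{Lma}\label{lm-A1}
Let $B$ be a ball of radius $R$ and let $A\in\cA(B)$. There is $g\in W^{1,2}(B,G)$ with
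\[
\|A^g\|_{L^2(B)}\le C_m\,R\,\|F_A\|_{L^2(B)} .
\]
\end{Lma}
{\bf Proof of lemma~\ref{lm-A1}.}
We may take $R=1$. For $y\in B$ and $f\ge0$, put
\[
R_yf(x)=\int_0^1f(y+t(x-y))\,dt .
\]
We change variables in $x$ when $t\ge1/2$ and in $y$ when $t<1/2$. With Jensen's inequality this
gives, for $q=1$ and $q=2$,
\be\label{A.3}
\fint_B\|R_yf\|^q_{L^q(B)}\,dy\le2^m\|f\|_{L^q(B)}^q .
\ee
Take $A_j$ as in (\ref{A.1}), with $\sum_j\|F_{A_j}-F_A\|_{L^1}<\infty$. By (\ref{A.3}) there is
a point $y$ such that
\[
R_y|F_{A_j}|\to R_y|F_A|\ \mbox{ in }L^1(B),\qquad
\big\|R_y|F_A|\big\|_{L^2(B)}\le C\|F_A\|_{L^2(B)} .
\]
Let $g_j$ be the parallel transport of $A_j$ along the segments issuing from $y$. The smooth form
$b=A_j^{g_j}$ satisfies $\iota_{x-y}b=0$, and therefore
\[
b(x)=\int_0^1t\,\iota_{x-y}F_b(y+t(x-y))\,dt .
\]
Since $|F_b|=|F_{A_j}|$, condition (\ref{A.2}) holds with $f_j=2R_y|F_{A_j}|$. The lemma
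follows.\fin

\begin{Lma}\label{lm-A2}
Let $\bB\in\cA_{loc}(\R^m\times\R)$ coincide for $t<0$ with a time independent spatial form
$A^0$. There is $g\in W^{1,2}_{loc}(\R^{m+1},G)$, equal to $Id$ for $t<0$, such that $\bB^g$ has
no $dt$ component.
\end{Lma}
{\bf Proof of lemma~\ref{lm-A2}.}
Let $\bB_j$ and $A^0_j$ be the mollifications of $\bB$ and $A^0$ at scale $1/j$. Let $g_j$ be the
parallel transport of $\bB_j$ in the $t$ direction, normalized by $g_j=Id$ for $t\le-1/j$. The
form $\bB_j^{g_j}$ has no $dt$ component, so its time derivative is a component of its
curvature. Hence, for $t\ge-1$,
\[
|\bB_j^{g_j}|(x,t)\le|A_j^0|(x)+\int_{-1}^t|F_{\bB_j}|(x,s)\,ds .
\]
By (\ref{A.1}), condition (\ref{A.2}) holds on every bounded set. A diagonal subsequence
converges to the required $g$.\fin

\end{document}
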